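\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[small]{titlesec}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bX}{\mathbf{X}}

\begin{document}

\title{\scshape Equivalence of Logistic and Linear Regression for High-Dimensional Testing and Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inference for high-dimensional logistic regression has been developed one problem at a time, often under sparsity conditions attributed to the nonlinearity of the model. This paper shows that, under a Gaussian design with unknown covariance and a signal of constant strength, the nonlinearity has no asymptotic cost. Whatever can be tested or estimated consistently from $n$ logistic observations can be tested or estimated consistently from $(1+\delta)n$ observations of a homoscedastic linear model with matching Fisher information, and conversely, for every $\delta>0$. The result holds for arbitrary hypotheses and functionals, and for sparsity as large as $k\log p\le n^{1-c}$. The two models therefore have the same rates of convergence and the same sharp thresholds for testing, support recovery and multiple testing. A corresponding result is proved for the global null hypothesis. We also give a polynomial-time procedure that converts logistic data into linear data at this information level, with vanishing total variation error, whenever $k\log p=o(n)$. It carries the false discovery rate and power guarantees of any linear-model method over to binary outcomes.

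\bigskip
\noindent\emph{KEY WORDS}: Comparison of experiments; Detection boundary; False discovery rate; Minimax lower bound.
\end{abstract}

\section{INTRODUCTION}

Many association studies record a binary outcome together with far more covariates than subjects. The standard model for such data is
\begin{equation}\label{logit}
X_i\sim N(0,\Sigma),\qquad y_i\mid X_i\sim\text{Bernoulli}\big(f(X_i^\top\beta)\big),\qquad f(u)=\frac{e^u}{1+e^u},
\end{equation}
written here with a Gaussian design. The observations are independent, and $\theta=(\beta,\Sigma)\in\R^p\times\R^{p\times p}$ is unknown.

\subsection{Is the Logistic Model Harder than the Linear Model?}

\cite{MCL} constructed global and multiple tests for (\ref{logit}) when $\beta$ has $k=o(\sqrt n/\log^3p)$ nonzero entries. They noted that methods for linear regression do not apply directly to binary outcomes. They also found that nonlinearity kept them from relaxing the sparsity condition, even for known $\Sigma$. The obstacle is easy to describe. Linearizing $f$ around an estimator with error $\eps$ leaves a remainder of order $\eps^2$ in each observation. This is negligible at the scale $n^{-1/2}$ only if $\eps^2\asymp k\log p/n$ is $o(n^{-1/2})$. Lower bounds meet a similar difficulty, since divergences between logistic mixtures have no closed form.

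We ask whether these difficulties reflect a real difference between the models. Let $r=\|\beta\|_\Sigma=(\beta^\top\Sigma\beta)^{1/2}$ and
\[
J(r)=\E\dot f(rG),\qquad G\sim N(0,1).
\]
This is the Fisher information of (\ref{logit}) in any direction of unit $\Sigma$-norm that is $\Sigma$-orthogonal to $\beta$. The linear model with the same information is
\begin{equation}\label{linear}
X_i\sim N(0,\Sigma),\qquad z_i=\sqrt{J(r)}\,X_i^\top\beta+\xi_i,\qquad \xi_i\sim N(0,1).
\end{equation}
The paper makes three contributions.
\begin{enumerate}
\item We prove that (\ref{logit}) and (\ref{linear}) consistently solve the same problems at the same sample size, up to a factor $1+\delta$ (Theorem \ref{main}). The parameter space may be any set on which $r$ is bounded away from $0$ and $\infty$ and $\beta$ can be estimated at some polynomial rate. Upper and lower bounds pass in both directions, and thresholds keep their exact constants. This holds even for problems whose thresholds are not yet known.
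\item We construct a polynomial-time map from $n$ logistic observations to $n-o(n)$ observations that are close in total variation to a linear regression sample (Theorems \ref{rot} and \ref{data}). The map preserves $\Sigma$ and the direction of $\beta$, attains the information $J(r)$, and uses no knowledge of $\Sigma$.
\item We apply these results to testing. The detection boundary for $H_0:\beta=0$ equals that of a linear model for any class of covariance matrices. For $\Sigma=I$ this gives the sharp boundary for highly sparse $\ell_2$ alternatives, a case left open by \cite{MCL}. Linear-model procedures that control the false discovery rate (FDR) yield logistic procedures with the same asymptotic guarantees.
\end{enumerate}

\subsection{Other Related Work}

Debiased inference for logistic regression \citep{vdG,Guo,CGM} assumes sparsity of smaller order than $\sqrt n$. For linear regression much is known beyond this range; see \cite{ITV}, \cite{CG}, \cite{JM} and \cite{BZ}. Results for binary outcomes beyond it concern particular tasks. Examples are conditional independence tests with a known covariate law \citep{CFJL}, and specific estimators or product priors when $p\asymp n$ \citep{SC,Barbier}.

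Under a Gaussian design, least squares recovers the direction of $\beta$ despite a nonlinear link \citep{Brillinger,LD}. \cite{PV} and \cite{TAH} showed that the Lasso behaves as it would in a suitable linear model. Those results describe one estimator, whereas ours compare all procedures. \cite{GN} proved Le Cam equivalence of nonparametric generalized linear models to Gaussian models for smoothness above $1/2$, which is the analogue of $k\log p\ll\sqrt n$.

Our proofs use several existing tools. Random rotations were used in reductions between statistical problems by \cite{BB}, and signed kernels by \cite{LBP}. The replacement of observations one at a time is the tensorization of the less noisy order of \cite{KM}, in the $\chi^2$ form of \cite{MP}. The main new step combines these last two tools. A logistic observation is nearly a signed mixture of Gaussian ones, and the signed part can be paid for with a small fraction of additional data.

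\subsection{Organization of the Paper and Notations}

Section 2 states the equivalence, and Section 3 presents the conversion procedure. Section 4 gives the applications to testing, and Section 5 discusses limitations. The theorems are proved in Section 6 and the lemmas in Section 7.

We write $\|\cdot\|$ for the Euclidean or Hilbert norm, $\bX$ for the matrix with rows $X_i^\top$, and $G,G'$ for independent standard normal variables. Total variation distance and Kullback--Leibler divergence are denoted by $\TV$ and $\KL$. Sample sizes are rounded to integers. Limits are taken as $n\to\infty$, and $p$ may depend on $n$ arbitrarily. The constants $C,c$ may change between occurrences and never depend on $n$ or $p$.

\section{EQUIVALENCE OF THE TWO MODELS}

\subsection{The Main Theorem}

Let $\Theta_n$ be a set of pairs $\theta=(\beta,\Sigma)$. We use the following conditions.

\smallskip
({\bf A1}). On $\Theta_n$, the matrix $\Sigma$ is positive definite and $\|\beta\|_\Sigma\le R$ for a constant $R$.

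({\bf A2}). There is $c>0$ such that, for every $\delta>0$ and in each of the models (\ref{logit}) and (\ref{linear}), some estimator $\hat\beta$ based on $\delta n$ observations satisfies $\sup_{\Theta_n}P(\|\hat\beta-\beta\|_\Sigma>n^{-c})\to0$.
\smallskip

The leading example, with $p\to\infty$ and $M$ a constant, is
\[
\Theta(k)=\big\{(\beta,\Sigma):\|\beta\|_0\le k,\ \|\beta\|_\Sigma\le R,\ M^{-1}\le\lambda_{\min}(\Sigma)\le\lambda_{\max}(\Sigma)\le M\big\}.
\]
Every subset of $\Theta(k)$ satisfies (A2) if $k\log p\le n^{1-c_0}$ for some $c_0>0$. Indeed, $\ell_1$-penalized estimators have error $O_P(\sqrt{k\log p/n})$ in both models \citep{NRWY}. In (\ref{linear}) they estimate $\sqrt{J(r)}\beta$, and $r^2$ can be estimated at rate $n^{-1/2}$ because
\begin{equation}\label{Jfacts}
\E z_i^2=1+r^2J(r),\qquad \frac{d\{r^2J(r)\}}{d(r^2)}\ge\frac{J(R)}2,\qquad \Big|\frac{dJ(r)}{d(r^2)}\Big|\le C .
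\end{equation}
The middle inequality follows from $r^2J(r)=r\E[Gf(rG)]$. No sparsity of $\Sigma^{-1}$ is required.

Let $\psi_n$ be any map from $\Theta_n$ into the unit ball of a separable Hilbert space. Denote by $\mathcal R^{\rm log}_m$ and $\mathcal R^{\rm lin}_m$ the minimax risk
\[
\inf_{\hat\psi}\sup_{\theta\in\Theta_n}\E_\theta\|\hat\psi-\psi_n(\theta)\|^2
\]
based on $m$ observations from (\ref{logit}) and from (\ref{linear}), respectively.

\begin{theorem}\label{main}
Assume (A1) and (A2), and fix $\delta>0$.
\begin{enumerate}
\item[(i)] If $\mathcal R^{\rm log}_n\to0$, then $\mathcal R^{\rm lin}_{(1+\delta)n}\to0$.
\item[(ii)] Suppose also that $\|\beta\|_\Sigma\ge r_0$ on $\Theta_n$ for a constant $r_0>0$. If $\mathcal R^{\rm lin}_n\to0$, then $\mathcal R^{\rm log}_{(1+\delta)n}\to0$.
\end{enumerate}
\end{theorem}

Since $\psi_n$ is arbitrary, the theorem covers the usual inferential tasks. Let $S$ be the support of $\beta$.

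\begin{corollary}\label{tasks}
Assume the conditions of Theorem \ref{main}(ii). If one of the following can be achieved uniformly over $\Theta_n$ with $n$ observations from either model, then it can be achieved with $(1+\delta)n$ observations from the other:
\begin{enumerate}
\item[(a)] testing a given subset of $\Theta_n$ against its complement with both errors tending to zero;
\item[(b)] recovering $S$ with probability tending to one;
\item[(c)] selecting a set $\hat S$ for which the FDR and $\E|S\setminus\hat S|/|S|$ both tend to zero;
\item[(d)] estimating a given functional $T_n(\theta)\in\R^{d_n}$ with error $o_P(\rho_n)$, for a given sequence $\rho_n>0$.
\end{enumerate}
The implication from the logistic to the linear model needs no lower bound on $\|\beta\|_\Sigma$, except that (c) requires $\beta\ne0$.
\end{corollary}

For example, when $\Sigma$ is known, a linear regression coefficient can be estimated at rate $n^{-1/2}$ whenever $k\log p=o(n)$ \citep{CG,BZ}. By (\ref{Jfacts}) and (d), a logistic coefficient can then be estimated at every rate $\rho_n\gg n^{-1/2}$ when $k\log p\le n^{1-c_0}$ and $r\ge r_0$. When $\Sigma$ is unknown, every impossibility result of type (a)--(d) for (\ref{linear}) holds for (\ref{logit}) as well.

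\subsection{Local Comparison of Bayes Risks}

Theorem \ref{main} rests on a local statement, which compares risks whether or not they vanish. For $\gamma\in\R^p$, let $\mathcal C(\gamma)$ be the set of centered Gaussian laws $\omega$ of $(X,w)\in\R^{p+1}$ under which $V=X^\top\gamma$ and $w$ are independent and standard normal. If $\gamma=0$, we require only $w\sim N(0,1)$, and $V$ is omitted from all formulas. For known numbers $a$ and $\eps\ge 0$, with $a=0$ when $\gamma=0$, put
\[
u=aV+\eps w,\qquad J=J\big(\sqrt{a^2+\eps^2}\big).
\]
Here $aV$ represents the part of the linear predictor found by a preliminary estimator, and $\eps w$ is the unobserved remainder. The covariance of $X$ and its relation to $w$ are unknown. Consider two experiments indexed by $\omega\in\mathcal C(\gamma)$:
\begin{align*}
\mathcal P&:\ \text{observe }(X,y),\quad y\mid X,w\sim\text{Bernoulli}(f(u));\\
\mathcal Q_\mu&:\ \text{observe }(X,\eta),\quad \eta=\mu w+\sqrt{1-\mu^2}\,\xi,\quad \xi\sim N(0,1)\text{ independent of }(X,w).
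\end{align*}
Given a finitely supported prior on pairs $(\psi,\omega)$ with $\|\psi\|\le1$, let $B(\mathcal E^m)$ be the Bayes risk for estimating $\psi$ under squared loss from $m$ observations of the experiment $\mathcal E$.

\begin{theorem}\label{local}
Suppose that $a^2+\eps^2\le R^2$, that $0<\eps\le n^{-c}$ for some $c>0$, and that $\mu^2/(J\eps^2)\to1$. Then, for every $\delta>0$,
\[
B\big(\mathcal Q_\mu^{(1+\delta)n}\big)\le B(\mathcal P^n)+o(1)\qquad\text{and}\qquad B\big(\mathcal P^{(1+\delta)n}\big)\le B(\mathcal Q_\mu^n)+o(1),
\]
uniformly over $p$, $\gamma$ and the prior.
\end{theorem}

\section{CONVERTING BINARY OUTCOMES TO GAUSSIAN OUTCOMES}

\subsection{Construction}

The procedure in Table \ref{alg} takes a preliminary estimator $\hat\beta$ and a number $\lambda$, both independent of the sample. It forms a working response from the fitted values and the residuals, and then rotates the whole sample. Its cost is $O(n^3+n^2p)$ arithmetic operations.

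\begin{table}[h!]
\centering
\caption{Conversion of a logistic sample $(\bX,y)$ of size $n$}\label{alg}
\begin{tabular}{cl}
\hline
Input: & $\hat\beta\in\R^p$ and $\lambda\in\R$;\\
Step 1: & $v\leftarrow\bX\hat\beta$ and $h\leftarrow y-f(v)$;\\
Step 2: & $e_1\leftarrow v/\|v\|$, \ $h_\perp\leftarrow h-\langle h,e_1\rangle e_1$, \ $e_2\leftarrow h_\perp/\|h_\perp\|$;\\
Step 3: & draw independent $G\sim N(0,1)$ and $\chi\ge0$ with $\chi^2\sim\chi^2_{n-1}$; \ $\eta\leftarrow Ge_1+\chi e_2$;\\
& (if $\hat\beta=0$, take $e_1=0$ and $\chi^2\sim\chi_n^2$);\\
Step 4: & draw a uniformly distributed $n\times n$ orthogonal matrix $O$;\\
Output: & $\tilde\bX=O\bX$ and $\tilde z=O(\lambda v+\eta)$.\\
\hline
\end{tabular}
\end{table}

\subsection{Theoretical Properties}

Let $L^n_{\theta,\kappa,\sigma}$ be the law of $n$ independent observations with $X_i\sim N(0,\Sigma)$ and $z_i\mid X_i\sim N(\kappa X_i^\top\beta,\sigma^2)$. Write $\beta=b\hat\beta+\beta_\perp$, where $\beta_\perp$ is $\Sigma$-orthogonal to $\hat\beta$, and $b=0$ if $\hat\beta=0$. Define
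\[
\eps=\|\beta_\perp\|_\Sigma\le\|\hat\beta-\beta\|_\Sigma,\qquad \sigma_*^2=\min_{t\in\R}\E(h_1-tv_1)^2,\qquad \kappa_*=J(r)/\sigma_* .
\]

\begin{theorem}\label{rot}
Let $\|\beta\|_\Sigma\le R$ and $n\ge4$. Let $\kappa$ satisfy $\sigma^2:=1-\kappa^2\eps^2\ge2/(4+R^2)$, as $\kappa=\kappa_*$ does. With $\lambda=\kappa b$, the output of Table \ref{alg} satisfies
\[
\KL\big(\mathrm{Law}(\tilde\bX,\tilde z)\,\big\|\,L^n_{\theta,\kappa,\sigma}\big)\le C\eps^2\big\{1+n(\kappa-\kappa_*)^2\big\},
\]
where $C$ depends only on $R$.
\end{theorem}

At $\kappa=\kappa_*$ the bound contains neither $n$ nor $p$. The usual requirement $n\eps^4\to0$ is thus replaced by $\eps\to0$. With $\hat\beta=0$ no tuning is needed, $\kappa_*=2J(r)$, and the bound is $Cr^2$. Under the global null the output is exactly a linear regression sample.

To choose $\lambda$ from the data we need only consistency.

\smallskip
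({\bf A3}). For known sequences $m_n=o(n)$ and $\eps_n\to0$, some estimator based on $m_n$ logistic observations satisfies $\sup_{\Theta_n}P(\|\hat\beta-\beta\|_\Sigma>\eps_n)\to0$.
\smallskip

We may assume $\eps_n\ge n^{-1/2}$. On $\Theta(k)$, the logistic Lasso with $m_n=\sqrt{nk\log p}$ satisfies (A3) whenever $k\log p=o(n)$.

Split the sample into blocks of sizes $m_n$, $m=n\sqrt{\eps_n}$ and $n'=n-m_n-m$. Compute $\hat\beta$ from the first block, and compute $v$ and $h_\perp$ on the second. If $\|v\|^2\le m\eps_n$, reset $\hat\beta=0$. Otherwise put
\[
\hat\lambda=\frac{\sum_i(y_i-1/2)v_i}{\|v\|^2}\cdot\frac{\sqrt m}{\|h_\perp\|}.
\]
Finally, apply Table \ref{alg} to the third block.

\begin{theorem}\label{data}
Assume (A1) and (A3). There are random variables $\kappa$ and $\sigma$, determined by $\theta$ and the first two blocks $\mathcal D$, such that
\[
\kappa-\sqrt{J(r)}\to0,\qquad\sigma\to1,\qquad \TV\big(\mathrm{Law}(\tilde\bX,\tilde z\mid\mathcal D),\,L^{n'}_{\theta,\kappa,\sigma}\big)\to0
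\]
in probability, uniformly over $\Theta_n$.
\end{theorem}

\section{GLOBAL AND SIMULTANEOUS TESTING}

\subsection{Global Hypothesis Testing}

Theorem \ref{main}(ii) excludes $\beta=0$ for a reason. In (\ref{linear}) the responses alone carry information about $r$, while in (\ref{logit}) they are fair coin tosses for every $\beta$. Near zero, the appropriate linear model is the one whose responses have variance one:
\begin{equation}\label{matched}
X_i\sim N(0,\Sigma),\qquad z_i=\tfrac12X_i^\top\beta+\sqrt{1-r^2/4}\;\xi_i .
\end{equation}
By the minimax error of a testing problem we mean the smallest possible sum of the maximal type I and type II error probabilities.

\begin{corollary}\label{global}
Consider testing $H_0:\beta=0$, with $\Sigma$ in any class of positive definite matrices, against any set of pairs $(\beta,\Sigma)$ with $\Sigma$ positive definite and $\|\beta\|_\Sigma=r_n\in(0,n^{-c}]$. Fix $\delta>0$. If the minimax error with $n$ observations tends to $0$ in one of the models (\ref{logit}) and (\ref{matched}), then with $(1+\delta)n$ observations it tends to $0$ in the other. If it tends to $1$ with $(1+\delta)n$ observations in one model, then it tends to $1$ with $n$ observations in the other.
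\end{corollary}

No sparsity or eigenvalue condition is involved. For an explicit case, let $\varphi(\vartheta)=\sqrt{2\vartheta-1}$ for $1/2<\vartheta\le3/4$, and $\varphi(\vartheta)=\sqrt2(1-\sqrt{1-\vartheta})$ for $3/4<\vartheta<1$.

\begin{corollary}\label{sharp}
Let $\Sigma=I$, $p\to\infty$, $k=p^{1-\vartheta}$ with $\vartheta\in(1/2,1)$, and $k\log p\le n^{1-c_0}$. In model (\ref{logit}), the minimax error for testing $\beta=0$ against
\[
\big\{\beta:\|\beta\|_0\le k,\ x\sqrt{k\log p/n}\le\|\beta\|\le R\big\}
\]
tends to $0$ if $x>2\varphi(\vartheta)$, and to $1$ if $0<x<2\varphi(\vartheta)$.
\end{corollary}

\subsection{Large-Scale Multiple Testing}

Multiplying $\beta$ by $\kappa>0$ changes neither its support nor its signs. Since the false discovery proportion is bounded, Theorem \ref{data} immediately gives the following.

\begin{corollary}\label{fdr}
Assume (A1) and (A3). Suppose that a procedure for testing $H_{0,j}:\beta_j=0$, $1\le j\le p$, has FDR at most $\alpha+o(1)$ under $L^{n'}_{\theta,\kappa,\sigma}$, along every sequence with $\theta\in\Theta_n$, $\kappa-\sqrt{J(r)}\to0$ and $\sigma\to1$. Applied to the converted data, it has FDR at most $\alpha+o(1)$ in the logistic model, uniformly over $\Theta_n$. The same holds for bounds on the directional FDR, the family-wise error rate and the power.
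\end{corollary}

The conversion needs only $k\log p=o(n)$. Any further condition comes from the linear-model procedure itself.

\section{DISCUSSION}

Under a Gaussian design, the limits of consistent inference for binary outcomes are those of linear regression, and the link enters through the single number $J(r)$. In particular, a barrier at sparsity $\sqrt n$ arises in the logistic model only where it also arises in the linear model.

The results have several limitations. The proofs use the rotation invariance of the Gaussian design, so they do not cover the bounded designs also treated by \cite{MCL}. The signal strength must be bounded. Theorem \ref{main} needs a polynomial preliminary rate, and we do not know whether consistency suffices, as it does in Theorem \ref{data}. Theorem \ref{main} also concerns vanishing risks. It does not assert Le Cam equivalence, and it makes no claim about computation. Among our comparisons, only those of Section 3 come with an algorithm, and we have not studied its finite-sample performance numerically.

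\section{PROOFS OF THE MAIN THEOREMS}

We prove Theorems \ref{rot} and \ref{data} first, followed by Theorems \ref{local} and \ref{main}. Under any $\omega\in\mathcal C(\gamma)$, Gaussian regression gives
\begin{equation}\label{decomp}
X=Vg_1+wg_2+Z,
\end{equation}
where $g_1,g_2\in\R^p$, and $Z$ is centered Gaussian and independent of $V$, $w$ and the response. Only $g_1$, $g_2$ and the law of $Z$ depend on $\omega$.

\paragraph{Proof of Theorem \ref{rot}.} We use a version of the theorem for the experiment $\mathcal P$. Fix $t\in\R$ and put
\[
h=y-f(tV),\qquad \zeta=h-\E[hV]V,\qquad\sigma_*^2=\E\zeta^2,\qquad\mu_*=J\eps/\sigma_* .
\]
From $n$ observations form $\eta$ and $O$ as in Table \ref{alg}, with $e_1$ the unit vector along $(V_1,\dots,V_n)$.

\begin{lemma}\label{rotlem}
If $a^2+\eps^2\le R^2$, then
\begin{equation}\label{sigma}
J+J^2\eps^2\le\sigma_*^2\le J+\E(u-tV)^2/16,\qquad 1-\mu_*^2\ge4/(4+R^2).
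\end{equation}
If also $n\ge4$ and $1-\mu^2\ge2/(4+R^2)$, then for every $\omega\in\mathcal C(\gamma)$,
\[
\KL\big(\mathrm{Law}(O\bX,O\eta)\,\|\,\mathcal Q^n_\mu\big)\le C\eps^2+Cn(\mu-\mu_*)^2,
\]
where $C$ depends only on $R$.
\end{lemma}

Apply the lemma with $t=\|\hat\beta\|_\Sigma$, $\gamma=\hat\beta/t$, $w=X^\top\beta_\perp/\eps$ and $\mu=\kappa\eps$. If $\hat\beta=0$ take $\gamma=0$, and if $\eps=0$ take $w$ independent of $X$. Then $\mu_*=\kappa_*\eps$. Under $\mathcal Q_\mu$,
\[
\lambda X^\top\hat\beta+\eta=\kappa(bX^\top\hat\beta+\eps w)+\sigma\xi=\kappa X^\top\beta+\sigma\xi .
\]
The theorem follows by data processing. \qed

\paragraph{Proof of Theorem \ref{data}.} With probability tending to one, $\|\hat\beta-\beta\|_\Sigma\le\eps_n$, and $\|v\|/\sqrt m$ is within a factor 2 of $\|\hat\beta\|_\Sigma$. We work on this event.

If $\hat\beta$ is reset, then $r\le2\sqrt{\eps_n}+\eps_n$. Theorem \ref{rot} applies with $\kappa=2J(r)$ and gives the bound $Cr^2\to0$. Also $\kappa-\sqrt{J(r)}\to0$, because $J(0)=1/4$.

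Otherwise $\|\hat\beta\|_\Sigma\ge\sqrt{\eps_n}/2$, so $|b-1|\le2\sqrt{\eps_n}$. Stein's identity gives $\E[(y_1-1/2)v_1]=J(r)b\,\E v_1^2$. By Chebyshev's inequality, the first factor of $\hat\lambda$ equals $J(r)b+O_P((m\eps_n)^{-1/2})$, and the second equals $1/\sigma_*+O_P(m^{-1/2})$. Hence $\kappa=\hat\lambda/b$ satisfies
\[
n(\kappa-\kappa_*)^2=O_P(\eps_n^{-3/2}).
\]
In particular $\kappa-\kappa_*\to0$, while $\kappa_*-\sqrt{J(r)}\to0$ by (\ref{sigma}). The bound in Theorem \ref{rot} is $O_P(\sqrt{\eps_n})$.

In both cases $\sigma\to1$, and Pinsker's inequality completes the proof. \qed

\paragraph{Proof of Theorem \ref{local}.} For $1-\mu^2\le s^2\le1$, let $\mathcal G_{\mu,s}$ be the following experiment. Draw independent standard normal $V$ and $\eta$, draw $w\sim N(\mu\eta,s^2)$, and observe $V$, $\eta$ and the vector $X$ given by (\ref{decomp}). When $s^2=1-\mu^2$, this is $\mathcal Q_\mu$.

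\begin{lemma}\label{complem}
Assume the conditions of Theorem \ref{local}. Let $\mathcal E$ be either $\mathcal P$, or $\mathcal Q_{\mu'}$ with $\mu'^2/(J\eps^2)\to1$. Then, for every $\delta>0$,
\[
B\big(\mathcal G_{\mu,s}^{(1+\delta)n}\big)\le B(\mathcal E^n)+o(1),
\]
uniformly over $p$, $\gamma$, $s$ and the prior.
\end{lemma}

The first inequality of the theorem is the case $\mathcal E=\mathcal P$. For the second, use Lemma \ref{rotlem} with $t=a$. By (\ref{sigma}), $\mu_*^2/(J\eps^2)=J/\sigma_*^2\to1$. The two lemmas and Pinsker's inequality then give
\[
B\big(\mathcal P^{(1+\delta)n}\big)\le B\big(\mathcal Q_{\mu_*}^{(1+\delta)n}\big)+C\eps\le B(\mathcal Q_\mu^n)+o(1).
\]
\qed

\paragraph{Proof of Theorem \ref{main}.} Call the model in the hypothesis of (i) or (ii) the source, and the other model the target. The idea is to move each $\theta$ into a known local class by a perturbation too small to affect consistency.

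\emph{Step 1: Reduction to Bayes risks.} Let $\nu$ be a probability measure dominating the target experiment. Estimators with values in the unit ball form a convex, weakly compact subset of the Hilbert-valued space $L^2(\nu)$. Each risk is convex and continuous on this set, and hence weakly lower semicontinuous. By the minimax theorem, the minimax risk is the supremum of the Bayes risks over finitely supported priors. It is therefore enough to show that the Bayes risk in the target tends to zero along any sequence of such priors.

\emph{Step 2: Localization.} For $\gamma\ne0$, regress $X^\top\beta$ on $X^\top\gamma$:
\[
X^\top\beta=a_\theta X^\top\gamma+W,\qquad\eps_\theta^2=\E W^2 .
\]

\begin{lemma}\label{auxlem}
Assume (A1) and (A2). Consider $3\delta n$ observations from (\ref{linear}), or from (\ref{logit}) if $r\ge r_0$ on $\Theta_n$. From them one can compute $(\gamma,a,\hat s)$ with $\gamma\neq0$ such that, uniformly over $\Theta_n$, $P(\eps_\theta>n^{-c})\to0$ and
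\[
\big|\|\gamma\|_\Sigma-1\big|+|a-a_\theta|+|\hat s-\eps_\theta^2|=O_P(n^{-1/2}).
\]
\end{lemma}

Apply the lemma to a first block of target observations. Fix $A>0$. Let $E_A$ be the event that $\eps_\theta\le n^{-c}$ and the displayed sum is at most $A/\sqrt n$. Put $\eps^2=\hat s+2A/\sqrt n$. On $E_A$,
\[
\Delta:=\eps^2-\eps_\theta^2\in[A/\sqrt n,\,3A/\sqrt n].
\]
Thus, for large $n$, we have $0<\eps\le n^{-c'}$ for some $c'>0$, and $a^2+\eps^2\le(R+1)^2$.

\emph{Step 3: Perturbation of the parameter.} Under $\theta$, write $X=(X^\top\gamma)g_1+X'$ with $X'$ independent of $X^\top\gamma$. Then $W=X'^\top\beta$. On $E_A$, define $\omega(\theta)$ as the law of
\[
X=Vg_1+X',\qquad w=(W+\sqrt\Delta\,G)/\eps,
\]
where $V$ and $G$ are standard normal and $V,G,X'$ are independent. Since $g_1^\top\gamma=1$ and $X'^\top\gamma=0$, we have $\omega(\theta)\in\mathcal C(\gamma)$.

Define the local version of the logistic model to be $\mathcal P$ at $\omega(\theta)$. Define the local version of the linear model by $z=\sqrt J(aV+\eps w)+\xi$. The known transformation $\eta=(z-\sqrt JaV)/\sqrt{1+J\eps^2}$ identifies it with $\mathcal Q_\mu$, where $\mu^2=J\eps^2/(1+J\eps^2)$.

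We claim that, for one observation, the $\chi^2$ divergence in either direction between each model and its local version is at most $C_A/n$. The two laws of $X$ differ only in the variance of $X^\top\gamma$, and by $O(A/\sqrt n)$. It remains to compare the responses given $X$.

In the logistic case the two success probabilities are $f(a_\theta V+W)$ and $\E_Gf(aV+W+\sqrt\Delta G)$. The function $\log f$ is 1-Lipschitz and $|\ddot f|\le f$, and the same holds for $1-f$. So the log-ratio of the conditional probabilities is at most $|a-a_\theta||V|+C\Delta$ in absolute value.

In the linear case $|J-J(r)|=O(A/\sqrt n)$ by (\ref{Jfacts}). The conditional laws are normal. Their means differ by $O(A/\sqrt n)(|V|+|W|)$, and their variances are $1$ and $1+J\Delta$.

The claim follows in both cases. For $O(n)$ observations the $\chi^2$ divergences are therefore bounded. By the Cauchy--Schwarz inequality, every loss $\ell\in[0,4]$ satisfies
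\begin{equation}\label{contig}
\E_{\omega(\theta)}\ell\le C_A\sqrt{\E_\theta\ell},\qquad \E_\theta\ell\le C_A\sqrt{\E_{\omega(\theta)}\ell}.
\end{equation}

\emph{Step 4: Conclusion.} Condition on the first block and on $E_A$. Then $(\gamma,a,\eps)$ is fixed, and the conditional law of $(\psi_n(\theta),\omega(\theta))$ is a finitely supported prior. By hypothesis and (\ref{contig}), its Bayes risk with $n$ observations of the local source is $o(1)$. By Theorem \ref{local}, so is its Bayes risk with $(1+\delta)n$ observations of the local target. By (\ref{contig}) again, the same holds for the actual target. All these bounds are uniform in the first block.

The Bayes risk with $(1+4\delta)n$ target observations is thus at most $4P(E_A^c)+o(1)$. Let $n\to\infty$ and then $A\to\infty$, and replace $\delta$ by $\delta/4$. \qed

\paragraph{Proof of Corollary \ref{tasks}.} Each task is equivalent to consistent estimation of a bounded $\psi_n$. For (a), take the indicator of the subset. For (b), take an orthonormal family indexed by the possible supports. For (c), take $\psi_n=1_S/\sqrt{|S|}$; the inner product $|S\cap\hat S|/\sqrt{|S||\hat S|}$ tends to one exactly when both error proportions tend to zero. For (d), take $\psi_n=\Phi(T_n/\rho_n)$, where $\Phi$ is the feature map of the Gaussian kernel, so that $\|\Phi(x)-\Phi(x')\|^2=2-2e^{-\|x-x'\|^2}$. In each case an estimator of $\psi_n$ yields a decision by rounding to a nearly closest vector of the stated form. \qed

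\paragraph{Proof of Corollary \ref{global}.} Take $\gamma=0$, $\eps=r_n$ and $\mu=r_n/2$. Put $w=X^\top\beta/r_n$ under an alternative, and let $w$ be independent of $X$ under the null. Then $\mathcal P$ is (\ref{logit}) and $\mathcal Q_\mu$ is (\ref{matched}).

By the minimax theorem, the minimax error is $1-\inf\TV(P_0,P_1)$, taken over finite mixtures $P_0$ of null laws and $P_1$ of alternative laws. With equal prior weights, the Bayes risk $B$ for the indicator of the alternative satisfies
\[
\TV(P_0,P_1)^2\le1-4B=\frac12\int\frac{(dP_0-dP_1)^2}{dP_0+dP_1}\le\TV(P_0,P_1).
\]
Both assertions now follow from Theorem \ref{local}. \qed

\paragraph{Proof of Corollary \ref{sharp}.} We use two published facts for $\Sigma=I$ and $k=p^{1-\vartheta}$.

First, let $k\log p=o(n)$ and $x'>\varphi(\vartheta)$. In the linear model with unknown noise level $\sigma$, the higher criticism test has vanishing errors against all $k$-sparse coefficient vectors of norm at least $\sigma x'\sqrt{k\log p/n}$ \citep[Section 4.2]{ITV}.

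Second, let $x'<\varphi(\vartheta)$. Suppose $\pi\in\R^p$ has $k$ uniformly placed nonzero entries, with random signs and a common magnitude at most $x'\sqrt{\log p}$. Then the resulting mixture of the laws $N(\pi,I)$ approaches $N(0,I)$ in total variation \citep{Ingster,ACP}.

For $x>2\varphi(\vartheta)$, apply Table \ref{alg} with $\hat\beta=0$, followed by higher criticism. Under the null the output is exactly linear. Under an alternative it is within divergence $CR^2$ of a linear model whose signal-to-noise ratio is at least $2rJ(r)$. This function is increasing, and it equals $r/2+o(r)$ as $r\to0$. So the type II error vanishes in that linear model. It also vanishes for the output, by the inequality $P(E)\le\{\KL(P\|Q)+\log2\}/\log\{1/Q(E)\}$.

For $x<2\varphi(\vartheta)$, give $\beta$ a uniform support and entries $\pm x\sqrt{\log p/n}$ with random signs. Argue as in Corollary \ref{global}, using Lemma \ref{complem} with $s=1$. In $\mathcal G_{\mu,1}$ we have $X_i\mid\eta_i\sim N(\eta_i\beta/2,I)$. Given $\eta$, a sufficient statistic has law $N(\|\eta\|\beta/2,I)$. With probability tending to one, the entries of its mean are at most $(1+\delta)(x/2)\sqrt{\log p}$ in magnitude. The second fact applies for small $\delta$. \qed

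\section{PROOFS OF TECHNICAL LEMMAS}

\paragraph{Proof of Lemma \ref{rotlem}.} \emph{Step 1: Population identities.} Let $d=y-f(u)$. Then $\E[d\mid V,w]=0$ and $\E d^2=J$. The variable $\zeta-d$ is the residual of $f(u)-f(tV)$ after projection on $V$. Together with Stein's identity, this gives
\[
\E[d\zeta]=J,\qquad\E[w\zeta]=J\eps,\qquad\sigma_*^2=J+\E(\zeta-d)^2 .
\]
The last expectation is at least $(\E[w(\zeta-d)])^2=J^2\eps^2$, and at most $\E(u-tV)^2/16$. Hence $\mu_*^2\le J\eps^2/(1+J\eps^2)$. Since $J\le1/4$, this proves (\ref{sigma}).

Put $\bar\zeta=\zeta/\sigma_*$ and
\[
U^*=\eps d+\frac{\mu_*^2w-\mu_*\bar\zeta}{1-\mu_*^2}.
\]
The identities above show that
\begin{equation}\label{orth}
\E[U^*V]=\E[U^*\bar\zeta]=\E[U^*w]=0,\qquad\E (U^*)^4\le C\eps^4 .
\end{equation}
From now on, $V,w,d,\bar\zeta,U^*$ denote the corresponding vectors in $\R^n$.

\emph{Step 2: A projection bound.} Let $(A_i,U_i)$ be i.i.d., where $A_i$ has dimension at most three. Suppose that $\E A_iA_i^\top\succeq cI$, $\E\|A_i\|^8\le C$ and $\E[A_iU_i]=0$. If $\Pi$ is the projection on the columns of the matrix $A$ with rows $A_i^\top$, then
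\begin{equation}\label{proj}
\E\|\Pi U\|^2\le C(\E U_1^4)^{1/2}.
\end{equation}
To see this, consider the event $A^\top A\succeq cnI/2$. On it, $\|\Pi U\|^2\le2\|A^\top U\|^2/(cn)$, and the right side has mean $(2/c)\E[\|A_1\|^2U_1^2]$. The complement has probability $O(n^{-2})$ by a fourth moment bound. Since $\E\|U\|^4\le n^2\E U_1^4$, the Cauchy--Schwarz inequality gives (\ref{proj}).

\emph{Step 3: Reduction to the law of $w$.} Let $\mathbf Z$ have rows $Z_i^\top$ as in (\ref{decomp}). The matrix $O\mathbf Z$ has the law of $\mathbf Z$ and is independent of $(OV,O\eta,Ow)$. So it suffices to bound the divergence for this triple.

Condition on $(V,y,\eta)$. Let $\nu$ be the conditional law of $w$, and let $Q=N(\mu\eta,s^2I_n)$ with $s^2=1-\mu^2$. By construction, $(V,\eta)$ has the same Gram matrix law as two independent standard normal vectors. Hence $OV$ and $O\eta$ are independent standard normal vectors. If $w$ were drawn from $Q$, the triple would have exactly its law under $\mathcal Q_\mu^n$.

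Let $H$ be the group of orthogonal matrices that fix $e_1$ and $e_2$, and let $\bar\nu$ be the average of $\nu$ over $H$. Right multiplication by an element of $H$ does not change the law of $O$. Replacing $\nu$ by $\bar\nu$ therefore does not change the law of the triple. Consequently the divergence in the lemma is at most $\E\,\KL(\bar\nu\|Q)$.

\emph{Step 4: The logarithmic Sobolev inequality.} Put $F=d\nu/dQ$. The conditional density of $w$ is proportional to $e^{-\|w\|^2/2}$ times the logistic likelihood. Therefore
\[
U:=\nabla\log F(w)=\eps d+\frac{\mu^2w-\mu\eta}{1-\mu^2}.
\]
The measure $Q$ is $H$-invariant, so $\bar F=d\bar\nu/dQ$ equals $\int_HF(T\,\cdot)\,dT$.

Let $\Pi_x$ be the projection on the span of $e_1,e_2,x$. Since $\bar F$ is constant on the orbits of $H$, its gradient at $x$ lies in this span. Using $\Pi_xT^\top=T^\top\Pi_{Tx}$, we obtain
\[
\nabla\bar F(x)=\int_HT^\top\Pi_{Tx}\nabla F(Tx)\,dT,\qquad
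\frac{\|\nabla\bar F(x)\|^2}{\bar F(x)}\le\int_H\frac{\|\Pi_{Tx}\nabla F(Tx)\|^2}{F(Tx)}\,dT .
\]
The inequality of \cite{Gross} states that $\KL(\bar\nu\|Q)\le(s^2/2)\int\|\nabla\bar F\|^2/\bar F\,dQ$. After removing the conditioning, this gives
\[
\E\,\KL(\bar\nu\|Q)\le\tfrac12\E\|\Pi_wU\|^2\le\E\|\Pi_wU^*\|^2+\E\|U-U^*\|^2 .
\]

The range of $\Pi_w$ is spanned by $V,\bar\zeta,w$. Their population covariance has smallest eigenvalue $1-\mu_*\ge c$. By (\ref{orth}) and (\ref{proj}), the first term is at most $C\eps^2$. For the second term,
\[
\|U-U^*\|\le C|\mu-\mu_*|(\|w\|+\|\eta\|)+C\eps\|\eta-\bar\zeta\|,\qquad \E\|w\|^2=\E\|\eta\|^2=n .
\]
It remains to show that $\E\|\eta-\bar\zeta\|^2\le C$. The part $\bar\zeta_\perp$ of $\bar\zeta$ orthogonal to $e_1$ is a positive multiple of $e_2$, so
\[
\eta-\bar\zeta=(G-\langle\bar\zeta,e_1\rangle)e_1+(\chi-\|\bar\zeta_\perp\|)e_2 .
\]
Here $\E\langle\bar\zeta,e_1\rangle^2\le C$ by (\ref{proj}), and $\E(\chi-\sqrt n)^2\le C$. Moreover,
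\[
\big|\|\bar\zeta_\perp\|-\sqrt n\big|\le|\langle\bar\zeta,e_1\rangle|+\big|\|\bar\zeta\|^2-n\big|/\sqrt n ,
\]
and the right side has bounded second moment. \qed

\paragraph{Proof of Lemma \ref{complem}.} Fix $\delta\in(0,1/4)$ and an integer $K\ge3$ with $Kc>1$. A large constant $L\ge1$ will be chosen in terms of $\delta$, $K$ and $R$. Constants written $C$ may depend on $K$ but not on $L$.

\emph{Step 1: Conditioning on the labels.} Call $D=(V,y)$ or $D=(V,\eta)$ the label of an observation from $\mathcal E$. The law of $D$ and the conditional law $\nu_D$ of $w$ do not depend on $\omega$. An observation is generated by drawing $D$, then $w\sim\nu_D$, and then $X$ from (\ref{decomp}). Let $m_D=\E[w\mid D]$.

For $\mathcal P$, the density of $\nu_D$ is proportional to $e^{-w^2/2}\ell(\eps w)$, where $\ell(x)=f((2y-1)(aV+x))$. Integration by parts gives $m_D=\eps\E[y-f(u)\mid D]$. Hence $|m_D|\le\eps$ and $\E m_D^2\le J\eps^2$. For $\mathcal Q_{\mu'}$, we have $\nu_D=N(\mu'\eta,1-\mu'^2)$. In both cases $t_D=m_D/\mu$ satisfies
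\begin{equation}\label{labels}
\E[t_DV]=0,\qquad\E t_D^2\le1+o(1),\qquad\E t_D^4\le C .
\end{equation}

\emph{Step 2: A signed mixture of Gaussian laws.} Define
\[
\nu_j=N(m_D+sjL\eps,\,s^2),\qquad j=0,\dots,K-1.
\]
Put $x=(w-m_D)/s$, and let $\Lambda(x)=d\nu_D/d\nu_0$. Up to an additive constant, $\log\Lambda(x)$ equals
\[
-m_Dsx+\frac{1-s^2}2x^2+\log\ell(\eps m_D+s\eps x)\qquad\text{or}\qquad\Big(1-\frac{s^2}{1-\mu'^2}\Big)\frac{x^2}2
\]
in the two cases. Every derivative of $\log f$ is bounded. So $\Lambda(x)=e^{\Psi(\eps x)}$, where $|\Psi'(t)|\le C(1+|t|)$ and $|\Psi^{(l)}|\le C$ for $2\le l\le K$, uniformly in $D$. Since $\E\Lambda(G)=1$, Jensen's inequality gives $\Psi(0)\le C$. For large $n$ it follows that
\[
\E[\Lambda^{(l)}(G)^2]\le C\eps^{2l},\qquad l\le K.
\]

Expand $\Lambda=\sum_l\alpha_lH_l/l!$ in the monic Hermite polynomials, so that $\alpha_l=\E\Lambda^{(l)}(G)$. Then $\alpha_0=1$, and $\alpha_1=0$ by the choice of $m_D$. Also $|\alpha_l|\le C\eps^l$ for $l<K$, and
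\[
\sum_{l\ge K}\frac{\alpha_l^2}{l!}\le\sum_{l\ge K}\frac{\alpha_l^2}{(l-K)!}=\E[\Lambda^{(K)}(G)^2]\le C\eps^{2K}.
\]
The corresponding coefficients of $d\nu_j/d\nu_0$ are $(jL\eps)^l$. Let $c_j=c_j(D)$ solve the Vandermonde system
\[
\sum_jc_j=0,\qquad\sum_jc_jj^l=\frac{\alpha_l}{(L\eps)^l},\quad1\le l<K .
\]
Because $\alpha_1=0$, we have
\begin{equation}\label{tau}
\sum_j|c_j|\le\tau:=C/L^2 .
\end{equation}
Take $L$ large enough that $\tau\le\delta/10$. The measures $\nu_D$ and $\nu_0+\sum_jc_j\nu_j$ have the same Hermite coefficients of order less than $K$. Their $L^1$ distance is therefore $O(\eps^K)$.

Let $\bar\nu_j$ be $\nu_j$ conditioned on $|x|\le1/(KL\eps)$. This changes $\nu_j$ by $o(\eps^K)$ in $L^1$. On that interval $d\nu_j/d\nu_0\le e$, so $\bar\nu_j\le5\bar\nu_0$ for large $n$. Thus
\[
\bar\nu=\bar\nu_0+\sum_jc_j\bar\nu_j\ge(1-5\tau)\bar\nu_0
\]
is a probability measure within $O(\eps^K)$ of $\nu_D$. Since $n\eps^K\to0$, exchanging $\nu_D$ with $\bar\nu$, or $\nu_j$ with $\bar\nu_j$, in $O(n)$ observations changes any Bayes risk by $o(1)$.

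\emph{Step 3: Removing the signs.} Fix $D$ and any finitely supported prior $q$, and center $\psi$ under $q$. Let $p_{j,\omega}$ be the density of $X$ when $w\sim\bar\nu_j$, with respect to a common dominating measure. Put
\[
N_j=\int\psi\,p_{j,\omega}\,dq,\qquad M_j=\int p_{j,\omega}\,dq .
\]
Observing this $X$ reduces the Bayes risk by $I_j=\int\|N_j\|^2/M_j$. If instead $w\sim\bar\nu$, the reduction is
\[
I=\int\frac{\|N_0+\sum_jc_jN_j\|^2}{M_0+\sum_jc_jM_j}.
\]
Since $M_j\le5M_0$ and $\tau\le\delta/10$,
\[
M_0+\sum_jc_jM_j\ge\Big(1-\frac\delta2\Big)M_0\ge(1-\delta)M_0+\sum_j\frac{\delta|c_j|}{10\tau}M_j .
\]
The inequality $\|\sum_ix_i\|^2/\sum_iy_i\le\sum_i\|x_i\|^2/y_i$, valid for positive $y_i$, now gives
\begin{equation}\label{gain}
I\le\frac{I_0}{1-\delta}+\sum_j\pi_jI_j,\qquad\pi_j=\frac{10\tau|c_j|}{\delta},\qquad\sum_j\pi_j\le\frac{10\tau^2}{\delta}\le\delta .
\end{equation}

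Define two experiments, each of which first draws and reveals $D$. In $\mathcal E^-$, we observe $X$ with $w\sim\bar\nu$ with probability $(1-\delta)^2$, and nothing otherwise. In $\mathcal E^+$, we draw an index $j$ with probability $\pi_j$, assigning the remaining probability to $j=0$. We then observe $j$ and $X$ with $w\sim\bar\nu_j$. By (\ref{gain}),
\[
(1-\delta)^2I\le(1-\delta)I_0+\sum_j\pi_jI_j .
\]
So, for every prior, one observation of $\mathcal E^+$ reduces the Bayes risk at least as much as one of $\mathcal E^-$.

Now replace $N'$ observations of $\mathcal E^-$ by observations of $\mathcal E^+$ one at a time. At each step apply the last statement to the posterior given all the other observations. Take $N'=n/(1-\delta)^3$, so that at least $n$ observations of $\mathcal E^-$ are retained with probability tending to one. We obtain
\begin{equation}\label{plus}
B\big((\mathcal E^+)^{N'}\big)\le B\big((\mathcal E^-)^{N'}\big)\le B(\mathcal E^n)+o(1).
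\end{equation}

\emph{Step 4: Simulating $\mathcal E^+$ from Gaussian data.} Replace $\bar\nu_j$ by $\nu_j$. Then, given $(D,j)$, we have $w\sim N(\mu t,s^2)$ with $t=t_D+sjL\eps/\mu$. The extra shift is of order $L$, but by (\ref{tau}) and (\ref{gain}) it occurs with probability of order $L^{-4}$. Hence
\[
\E(t-t_D)^2\le\frac{C\tau^2L^2}{\delta}\le\frac{C}{\delta L^2}\le\delta^2
\]
once $L$ is large. By (\ref{labels}), the second moment matrix of $(V,t)$ is at most $(1+\delta+o(1))^2I$.

Draw $N'$ pairs $(D_i,j_i)$, and let $A'$ be the matrix with rows $(V_i,t_i)$. Take $N=(1+3\delta)^2N'$ observations of $\mathcal G_{\mu,s}$, and let $A$ be the matrix of their labels $(V_i,\eta_i)$. Their covariates satisfy
\[
\bX=A\,(g_1,\mu g_2)^\top+\mathbf E,
\]
where $\mathbf E$ is independent of $A$ and has i.i.d. centered Gaussian rows, distributed as $sGg_2+Z$. By Chebyshev's inequality, $A'^\top A'\preceq A^\top A$ with probability tending to one. On this event $T=A'(A^\top A)^{-1}A^\top$ is a contraction.

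Choose an $N'\times N$ matrix $T_0$ with orthonormal rows and $T_0A=0$, and set
\[
O=T+(I-TT^\top)^{1/2}T_0 .
\]
Then $OO^\top=I$ and $OA=A'$. So $O\mathbf E$ again has i.i.d. rows with the same Gaussian law, and
\[
O\bX=A'(g_1,\mu g_2)^\top+O\mathbf E
\]
has exactly the required conditional law, for every $\omega$. The construction does not use $\omega$. Therefore $B(\mathcal G_{\mu,s}^N)\le B((\mathcal E^+)^{N'})+o(1)$. Combined with (\ref{plus}), this proves the lemma, because $N/n=(1+3\delta)^2/(1-\delta)^3$ is arbitrarily close to one. \qed

\paragraph{Proof of Lemma \ref{auxlem}.} Use three blocks of size $\delta n$. Compute $\hat\beta$ from the first. If it is zero, replace it by any nonzero vector. In either case the $\Sigma$-distance $\eps_\theta$ from $\beta$ to the line through $\hat\beta$ is at most $n^{-c}$ with probability tending to one. Let $\tilde r^2$ be the average of $(X_i^\top\hat\beta)^2$ over the second block, and put $\gamma=\hat\beta/\tilde r$. Then $\|\gamma\|_\Sigma=1+O_P(n^{-1/2})$. All remaining averages are over the third block.

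In the linear model, (\ref{Jfacts}) gives an estimator $\hat r^2\in[0,R^2]$ of $r^2$ with error $O_P(n^{-1/2})$. We have
\[
\E[zX^\top\gamma]=\sqrt{J(r)}\,a_\theta\|\gamma\|_\Sigma^2,\qquad\eps_\theta^2=r^2-a_\theta^2\|\gamma\|_\Sigma^2 .
\]
So we may take $a$ to be the average of $z_iX_i^\top\gamma/\sqrt{J(\hat r)}$, and $\hat s=\hat r^2-a^2$.

In the logistic model, $\tilde r\in[r_0/2,2R]$ with probability tending to one, and $a_\theta-\tilde r\to0$ in probability. Define
\[
T(v)=\big(v\dot f(\tilde rv),\ \ddot f(\tilde rv)/2\big)^\top,\qquad \mathcal M(a,s)=\E\big[T(G)f(aG+\sqrt s\,G')\big],\quad s\ge0 .
\]
By Stein's identity, $\mathcal M$ is continuously differentiable up to $s=0$, and its Jacobian at $(\tilde r,0)$ is $\E[T(G)T(G)^\top]$. The two components of $T$ are linearly independent, because $\ddot f/\dot f=1-2f$ is not linear. So this matrix is positive definite, uniformly over $\tilde r\in[r_0/2,2R]$.

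By uniform continuity of the Jacobian, there is a constant $\delta_0>0$ such that $\|\mathcal M(x)-\mathcal M(x')\|\ge c\|x-x'\|$ on the rectangle $|a-\tilde r|\le\delta_0$, $0\le s\le\delta_0$. This rectangle contains $(a_\theta,\eps_\theta^2)$ with probability tending to one. The average of $T(X_i^\top\gamma)y_i$ equals $\mathcal M(a_\theta,\eps_\theta^2)+O_P(n^{-1/2})$, where the error includes the effect of $\|\gamma\|_\Sigma\ne1$. Let $(a,\hat s)$ be a point of the rectangle at which $\mathcal M$ is closest to this average. Its error is $O_P(n^{-1/2})$. \qed

\end{document}
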